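\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Growth of a perfect crystal face]{Growth of a perfect crystal face:\\ one monolayer at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Solid-on-Solid model, crystal growth, nucleation, Wulff construction}

\begin{abstract}
We study the Solid-on-Solid model of a crystal face exposed to a supersaturated vapour, at a fixed low temperature, and prove the classical law of growth by two-dimensional nucleation. As the supersaturation $h$ tends to zero, a face of side $L$ advances at speed $L^2\exp\{-(\Gamma+o(1))/h\}$, where $\Gamma$ is given by the Wulff construction for a step. This holds from $L$ of order $1/h$ up to exponentially large $L$. For still larger faces we find the nucleation rate, and we find the speed up to a factor $3$ in the exponent.
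\end{abstract}

\maketitle

\section{Introduction: Growth by two-dimensional nucleation}

The classical theory of crystal growth \cite{BD}, \cite{BCF} predicts that a face without dislocations hardly grows at all. Suppose that such a face is exposed to a vapour of small supersaturation $h>0$. Single atoms landing on it evaporate again. The face advances only when a fluctuation creates an island, one layer thick, which is large enough to survive. An island of area $a$ gains $ha$ and pays $w\sqrt a$ for the step around it, where $w$ is the Wulff constant of the step. The barrier is therefore
\begin{equation}\label{barrier}
\max_{a}\,(w\sqrt a-ha)=\frac{\Gamma}{h},\qquad \Gamma=\frac{w^2}{4}.
\end{equation}
Islands should thus appear at rate $e^{-\Gamma/h}$ per unit area, and a face of side $L$, if not too large, should grow at speed $L^2e^{-\Gamma/h}$. On an infinite face many islands share each layer, and the predicted speed is $e^{-\Gamma/3h}$ \cite{H}. In both cases the mobility of the face vanishes; compare \cite{Sp}.

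The rigorous results at fixed temperature concern systems which relax to an equilibrium. For the planar Ising model in a small field, Schonmann \cite{Sch} found the order of the logarithm of the relaxation time, and Schonmann and Shlosman \cite{SchS} identified the Wulff constant in it. For Solid-on-Solid (SOS) surfaces above a floor, slow layer-by-layer relaxation was established by Cesi and Martinelli \cite{CM}, by Caputo, Lubetzky, Martinelli, Sly and Toninelli \cite{CLMST1}, and by Gheissari and Lubetzky \cite{GL}. There the exponents are found up to multiplicative constants. A growing face has an additional difficulty. It never reaches equilibrium, its steady state is unknown, and every new layer starts from whatever the previous ones have left behind. We know of no earlier determination of its speed as $h\to0$ at fixed temperature.

Ioffe and Shlosman \cite{IS} study the equilibrium of a facet with a fixed amount of vapour. They represent the facet as a gas of oriented contours, in which both the energy and the deposited volume are additive, and they let the vapour act on it through the volume alone. The isoperimetric inequality then removes the contours of intermediate length. What remains is a variational problem for the area of one macroscopic monolayer, and its minimum describes the equilibrium.

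In this paper we also use such a contour gas, and we show that the barrier \eqref{barrier}, for an inexhaustible vapour, gives the speed of growth. The main step is an inequality which holds in a square of side of order $1/h$, whatever the surface looks like: from any configuration the crystal can gain free energy after crossing a barrier of at most $(\Gamma+o(1))/h$. Its proof uses the method of canonical paths \cite{Si}. For the opposite bound we use a restricted ensemble and the finite speed of propagation, as in \cite{Sch}, \cite{SchS}.

\section{Informal description of the result}

The face is an $L\times L$ torus. It is flat at time zero, and we look at its mean height at times tending to infinity. Only afterwards do we let $h\to0$. The critical island has diameter of order $1/h$, and we assume that it fits into the torus with room to spare. For all such $L$ we show that the nucleation rate per unit area is $e^{-(\Gamma+o(1))/h}$. For the speed there are two regimes.

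\medskip\noindent\textbf{I. $L\le e^{\kappa/h}$}, where $\kappa>0$ depends on the temperature.

The surface spends nearly all of its time in a flat state, with small defects only. After a time of about $L^{-2}e^{\Gamma/h}$ a critical monolayer appears, and the surface then settles in a higher flat state. The speed is
\[
L^2e^{-(\Gamma+o(1))/h}.
\]
This is the classical law, with the classical constant.

\medskip\noindent\textbf{II. $e^{\kappa/h}<L\le\infty$.}

Here we prove that the speed lies between $e^{-(\Gamma+o(1))/h}$ and $e^{-(\Gamma/3-o(1))/h}$. This gives the order of its logarithm, shows that the mobility vanishes, and proves the predicted value for the infinite face as an upper bound. We do not prove the matching lower bound in this regime.

\section{The model}

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2$ and $\mathbb T_\infty=\mathbb Z^2$. A configuration is a function $\phi:\mathbb T_L\to\mathbb Z$. We use the standard kinetics of \cite{GB}. At every site $x$ the height increases by one at rate $e^h$, and decreases by one at rate
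\[
e^{\beta(4-2n_x)},\qquad n_x=\#\{y\sim x:\ \phi(y)\ge\phi(x)\}.
\]
The rates are bounded. The process $\phi_t$ commutes with vertical shifts, and it is monotone: ordered configurations driven by the same clocks remain ordered. Unless stated otherwise it starts from $\phi_0\equiv0$. The lower and upper speeds are
\[
\underline v_L=\liminf_{t\to\infty}\frac{\mathbb E\phi_t(0)}{t},\qquad
\overline v_L=\limsup_{t\to\infty}\frac{\mathbb E\phi_t(0)}{t}.
\]

Let $L$ be finite, as it will be until Section \ref{s:main}. Put
\[
V(\phi)=\sum_x\phi(x),\qquad H(\phi)=\beta\sum_{x\sim y}|\phi(x)-\phi(y)|-hV(\phi),\qquad \mu(\phi)=e^{-H(\phi)}.
\]
The process is reversible with respect to the infinite measure $\mu$. For a set $\Lambda$ of sites let
\[
\cE_\Lambda(f)=e^h\sum_\phi\sum_{x\in\Lambda}\mu(\phi)\big(f(\phi+\delta_x)-f(\phi)\big)^2 .
\]
The Dirichlet form is $\cE=\cE_{\mathbb T_L}$. Write $\|f\|$ for the norm in $L^2(\mu)$, and set
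\[
\lambda_L=\inf_{f\ne0}\ \cE(f)/\|f\|^2 .
\]
The semigroup has norm $e^{-\lambda_Lt}$, and $\mathbb P(\phi_t\equiv0)=e^{-\lambda_Lt+o(t)}$. Thus $\lambda_L$ is the decay rate of the probability that the crystal fails to grow. We call $\lambda_L/L^2$ the \emph{nucleation rate}.

Throughout, $\beta$ is fixed and larger than an absolute constant, $h$ is small, and $L\ge100\beta/h$. Constants $C$ may depend on $\beta$, but not on $h$ or $L$. The symbol $o(\cdot)$ refers to $h\to0$ and is uniform in $L$.

\section{Contour weights}

Fix an integer $k$. Orient each dual edge which separates a site with $\phi\ge k$ from a site with $\phi<k$ so that the higher site is on its left. Where four such edges meet, join the north edge to the east one and the south edge to the west one. This splits the edges into closed curves, the \emph{level lines} of $\phi$. The sum of all level lines, over all $k$, is an integer $1$-chain $\partial\phi$. It is linear in $\phi$, and its $\ell^1$ norm $|\partial\phi|$ equals $\sum_{x\sim y}|\phi(x)-\phi(y)|$.

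A \emph{path} is a piece of a possible level line, and a \emph{contour} is a closed contractible path. For a contour $\gamma$, let $\chi_\gamma$ vanish outside $\gamma$ and equal $\pm1$ inside, the sign being $+$ if $\gamma$ runs counterclockwise. The signed area $a(\gamma)=V(\chi_\gamma)$ satisfies $|a(\gamma)|\le|\gamma|^2/16$.

Two contours $\gamma,\gamma'$ are \emph{compatible} if they are the level lines of $\chi_\gamma+\chi_{\gamma'}$. A contour is compatible with itself. Compatibility is decided at the places where the curves meet. So it also makes sense between a contour and an open path, if we declare the contours through the endpoints to be incompatible with the path. Finitely supported configurations on $\mathbb Z^2$ are in bijection with finite families $\omega$ of pairwise compatible contours, repetitions being allowed; see \cite[Section 5]{IS} and, for the present convention, \cite{La}. Under this bijection
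\[
\phi=\sum_{\gamma\in\omega}\chi_\gamma,\qquad
\mu(\phi)=\prod_{\gamma\in\omega}z(\gamma),\qquad z(\gamma)=e^{-\beta|\gamma|+ha(\gamma)} .
\]
The description is local. If all the level lines meeting a square are short contours, then those inside the square may be replaced by any compatible family inside it which is compatible with the remaining ones. The weight changes according to the product formula.

Let $\mathcal P$ be a finite set of contours such that
\begin{equation}\label{small}
z(\gamma)\le e^{-\beta|\gamma|/3}\quad\text{for all }\gamma\in\mathcal P .
\end{equation}
The \emph{gas on $\mathcal P$} is the probability measure $\nu$ on compatible families from $\mathcal P$ with the above weights. It is a polymer model with activities $z/(1-z)$, and its cluster expansion converges \cite{KP}. Write $\omega\sim\lambda$ if all contours of $\omega$ are compatible with the path $\lambda$. Then
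\begin{equation}\label{cluster}
\log\nu(\omega\sim\lambda)=-\sum_{\mathcal C\not\sim\lambda}\Phi(\mathcal C),\qquad
\sum_{\mathcal C\ni v}|\Phi(\mathcal C)|\,e^{|\mathcal C|}\le1 .
\end{equation}
Here $v$ is any dual vertex, and $|\mathcal C|$ is the total length of the cluster $\mathcal C$. In particular, $\omega$ avoids any given $n$ vertices with probability at least $e^{-n}$. Removing contours gives the Peierls bound
\begin{equation}\label{peierls}
\nu(\omega\text{ contains }\gamma_1,\dots,\gamma_j)\le\nu(\omega\sim\gamma_1)\prod_{i\le j}z(\gamma_i).
\end{equation}
Summing it over families of contours which surround a site $x$, we get
\begin{equation}\label{tail}
\nu\big(e^{|\phi(x)|}\big)\le C .
\end{equation}

Let $\nu^{\rm eq}$ be the gas of all contours of the plane at $h=0$, which exists by the same expansion. The weight of a path is
\[
q(\lambda)=e^{-\beta|\lambda|}\,\nu^{\rm eq}(\omega\sim\lambda).
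\]
Suppose that $\mathcal P$ contains all contours of length at most $h^{-1/2}$ within distance $h^{-1/2}$ of $\lambda$. In \eqref{cluster} the weights of bounded clusters converge as $h\to0$, and the long clusters are uniformly negligible. Hence
\begin{equation}\label{approx}
e^{-\beta|\lambda|}\,\nu(\omega\sim\lambda)=q(\lambda)\,e^{o(|\lambda|)} .
\end{equation}

\section{Estimates in the contour ensemble}

Let $Q$ be a square of dual vertices of side $\lceil60\beta/h\rceil$, and let $Q^+$ be the set of sites within distance $10\beta/h$ of it.

\medskip\noindent\emph{Moves.}
Let $0=u_0,u_1,\dots,u_N=u$ be integer functions supported in $Q^+$, consecutive ones differing by $\pm1$ at a single site. Let $\mathcal A$ be a set of configurations on which $H(\phi+u_j)\le H(\phi)+B$ for all $j$. Then
\begin{equation}\label{path}
\sum_{\phi\in\mathcal A}\mu(\phi)\big(f(\phi+u)-f(\phi)\big)^2\le N^2e^{B}\,\cE_{Q^+}(f).
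\end{equation}
This follows from the Cauchy--Schwarz inequality, since each map $\phi\mapsto\phi+u_j$ is injective and each transition enters $\cE$ with at least the smaller of the weights of its ends. If in addition $H(\phi+u)\le H(\phi)-G$ on $\mathcal A$, then
\begin{equation}\label{gain}
\sum_{\mathcal A}\mu f^2\le2N^2e^{B}\,\cE_{Q^+}(f)+2e^{-G}\|f\|^2 .
\end{equation}

Let $n\le\beta/h$. An \emph{$n$-move} is a function $u$ such that $\partial u$ is a closed dual walk of at most $n$ steps starting in $Q$, and $u$ vanishes outside the bounding rectangle of that walk. There are at most $|Q|4^{n+1}$ of them. Applying the isoperimetric inequality to the level sets of $u$ gives $\sum|u|\le n^2/16$.

Build $u$ row by row, one unit at a time. At each stage the completed part contributes at most $n$ to $|\partial u_j|$. The cut contributes at most $n/2+n/4$, because the variation of $u$ along a column is at least twice its maximum modulus there. The current site contributes at most $n$. So \eqref{path} holds for all configurations with
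\begin{equation}\label{movebarrier}
B=3\beta n+hn^2/16\le\tfrac72\beta n .
\end{equation}
Consequently
\begin{equation}\label{Dn}
\mathcal D_n(f):=\sum_{n\text{-moves }u}\ \sum_\phi\mu(\phi)\big(f(\phi+u)-f(\phi)\big)^2\le|Q|\,e^{4\beta n}\,\cE_{Q^+}(f).
\end{equation}

\medskip\noindent\emph{Relaxation of the short contours.}

\begin{lem}\label{l:poinc}
For every gas satisfying \eqref{small},
\[
\Var_\nu f\le2\sum_{\gamma\in\mathcal P}\nu\big[(f(\cdot+\chi_\gamma)-f)^2\big].
\]
\end{lem}

\begin{proof}
Resample the multiplicity of each $\gamma\in\mathcal P$ at rate one, given the other contours. Its conditional law is geometric with ratio $z(\gamma)$ if $\gamma$ is compatible with them, and is concentrated at $0$ otherwise. Define the distance between two families as the total length of the contours whose multiplicities differ.

If two families differ only at $\gamma$, the difference disappears at rate one. It spreads to an incompatible $\gamma'$ at rate at most $z(\gamma')$, and $\sum_{\gamma'\not\sim\gamma}z(\gamma')|\gamma'|\le|\gamma|/2$. By path coupling \cite{BuD} the mean distance contracts at rate $1/2$, so the spectral gap is at least $1/2$. It remains to note that a geometric law with ratio at most $1/4$ satisfies $\Var g\le\mathbb E(g(\cdot+1)-g)^2$.
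\end{proof}

\medskip\noindent\emph{Surfaces which are not flat.}
Call $\phi$ \emph{$\ell$-flat in $Q$} if every level line with a vertex in $Q$ has length at most $\ell$. Put $n_0=\lfloor\beta/4h\rfloor$. We shall see that $\Gamma$ is close to $4\beta^2$. The next lemma says that a surface which is not flat faces a strictly lower barrier, however rough it is.

\begin{lem}\label{l:rough}
Let $h^{-1/2}\le\ell\le n_0$, and let $\mathcal N$ be the set of configurations which are not $\ell$-flat in $Q$. Then
\[
\sum_{\mathcal N}\mu f^2\le e^{3.95\beta^2/h}\,\cE_{Q^+}(f)+e^{-\beta\ell/3}\|f\|^2 .
\]
\end{lem}

\begin{proof}
\textsc{Case 1.} Some level line $\gamma$ meeting $Q$ has length $n\in(\ell,n_0]$. We erase it, using the $n$-move $u=-\chi_\gamma$. By \eqref{movebarrier}, inequality \eqref{gain} holds for the set of configurations containing $\gamma$, with
\[
B\le\beta^2/h,\qquad G=\beta n-hn^2/16\ge\beta n/2 .
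\]
There are at most $|Q|4^n$ such contours.

\smallskip
\textsc{Case 2.} Some level line contains a piece $\lambda$ of exactly $n_0$ edges which starts in $Q$. We straighten this piece and grow an island against it.

Let $\lambda'$ be an L-shaped path with the same endpoints, and let $n'\le n_0$ be its length. First apply the $2n_0$-move $u$ with $\partial u=\lambda'-\lambda$. By \eqref{movebarrier} the energy rises by at most $2\beta^2/h$ on the way. Also $h\sum|u|\le\beta^2/64h$.

Next add $\mathbf 1_D$, where $D$ grows one site at a time up to a square of side $\lceil5\beta/h\rceil$. We keep $D$ between two squares of consecutive sides $s$ and $s+1$ with a fixed common corner, and we keep $|\partial\mathbf 1_D|\le4s+4$. If $n'<n_0/2$, put the corner at an endpoint of $\lambda$. If $n'\ge n_0/2$, then $\lambda'$ contains a straight segment of at least $n_0/4$ edges. In this case let the squares start at one end of the segment and lie along its right-hand side. Once $s\ge n_0/4$, at least $n_0/4$ edges of $\partial\mathbf 1_D$ cancel edges of $\lambda'$.

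We have $|\partial\phi-\lambda|=|\partial\phi|-n_0$ and
\[
\partial(\phi+u+\mathbf 1_D)=(\partial\phi-\lambda)+(\lambda'+\partial\mathbf 1_D).
\]
For either value of $n'$ it follows that, for $s\ge n_0/4$,
\[
H(\phi+u+\mathbf 1_D)-H(\phi)\le4\beta s-hs^2-\frac{\beta n_0}2+\frac{\beta^2}{64h}+4\beta\le\frac{3.9\beta^2}h .
\]
For $s<n_0/4$ the left side is at most $\beta^2/h$. For the final square it is at most $-5\beta^2/h$. So \eqref{gain} holds for the set of configurations containing $\lambda$, with $B=3.9\beta^2/h$ and $G=5\beta^2/h$. There are at most $|Q|4^{n_0}\le e^{\beta/h}$ such pieces.

\smallskip
In both cases $N$ is polynomial in $1/h$. Summing \eqref{gain} over $\gamma$ and $\lambda$ proves the lemma.
\end{proof}

\section{The step tension and the critical monolayer}

For $x\in\mathbb R^2$ the step tension is
\begin{equation}\label{tau}
\tau(x)=-\lim_{n\to\infty}\frac1n\log\sum_{\lambda:\,0\to nx}q(\lambda),
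\end{equation}
with the endpoints rounded to dual vertices. For a closed curve $P$ let $\mathcal W(P)$ be the integral of $\tau$ evaluated at the unit tangent. The Wulff constant $w$ is the minimum of $\mathcal W$ over the curves enclosing unit area, and $\Gamma=w^2/4$.

We need two facts from the theory of Dobrushin, Koteck\'y and Shlosman \cite[Chapters 4 and 5]{DKS}. For their use with SOS contours see \cite[Section 7]{IS}, \cite{CLMST2} and \cite{IST}.

\begin{prop}\label{p:dks}
Let $\beta$ be large.
\begin{itemize}
\item[(W1)] The limit \eqref{tau} exists and defines a norm. For every $\eta>0$ it is unchanged if the sum is restricted to the paths within distance $\eta n$ of the segment $[0,nx]$.
\item[(W2)] As $a\to\infty$, the sum of $q(\gamma)$ over the contours through a given vertex with $|a(\gamma)|\ge a$ is at most $\exp\{-w\sqrt a+o(\sqrt a)\}$.
\end{itemize}
\end{prop}

Since $e^{-(\beta+1)|\lambda|-1}\le q(\lambda)\le e^{-\beta|\lambda|}$, we have $(\beta-2)|x|_1\le\tau(x)\le(\beta+1)|x|_1$. Therefore
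\begin{equation}\label{wbounds}
4(\beta-2)\le w\le4(\beta+1),\qquad 3.99\beta^2\le\Gamma\le5\beta^2 .
\end{equation}

\medskip\noindent\emph{The barrier cannot be avoided.}
The maximum in \eqref{barrier} is attained at $a_*=(w/2h)^2$. Call a contour \emph{subcritical} if $|a(\gamma)|\le a_*$ and $|\gamma|\le n_*:=17\beta/h$. For such a contour
\[
h|a(\gamma)|\le\tfrac w2\sqrt{|a(\gamma)|}\le\tfrac w8|\gamma|,
\]
so \eqref{small} holds. Let $\mathcal R$ be the set of sums of compatible families of subcritical contours on the torus, and let $\nu^{\rm sub}=\mu(\cdot\mid\mathcal R)$ be the corresponding gas.

\begin{lem}\label{l:exit}
For every site $x$, the $\nu^{\rm sub}$-probability that a jump at $x$ can lead out of $\mathcal R$ is at most $e^{-(\Gamma-o(1))/h}$.
\end{lem}

\begin{proof}
A jump changes one level set. The lines $\gamma_1,\dots,\gamma_j$ of that level through the corners of $x$ are replaced by lines $\gamma'_1,\dots,\gamma'_{j'}$, with $j,j'\le8$. The total length changes by at most $4$. If it was at least $n_*-4$, then \eqref{small} and \eqref{peierls} bound the probability by $Ce^{-(\beta/3-2)n_*}\le Ce^{-\Gamma/h}$.

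Otherwise the new lines are contours of length below $n_*$, and the total signed area changes by one. To leave $\mathcal R$, one of them, say $\gamma_1'$, must have $|a(\gamma'_1)|>a_*$. Put $a_i=a(\gamma_i)$.

\smallskip
\textsc{Case 1.} $\sum a_i\le a_*$. The weights before and after the jump differ by a bounded factor. After the jump, the unchanged contours form a subcritical family compatible with $\gamma_1'$. By \eqref{approx} and (W2), the probability is at most
\[
e^{ha_*+o(1/h)}\sum_{\gamma'_1,\dots,\gamma'_{j'}}q(\gamma'_1)\prod_{i\ge2}e^{-\beta|\gamma'_i|}\le e^{ha_*-w\sqrt{a_*}+o(1/h)}=e^{-(\Gamma-o(1))/h}.
\]

\textsc{Case 2.} $\sum a_i>a_*$. Let $a_1$ be the largest area, so that $a_*/8\le a_1\le a_*$. There are polynomially many values of $(a_i)$, and we fix them. Apply \eqref{peierls}. By \eqref{approx} and (W2), the sum over $\gamma_1$ is at most $\exp\{-w\sqrt{a_1}+ha_1+o(1/h)\}$. For $i\ge2$ the sum of $z(\gamma_i)$ is at most
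\[
C\exp\big\{-4(\beta-2)\sqrt{|a_i|}+\tfrac w2\sqrt{|a_i|}\big\}\le C\exp\big\{-0.4\,w\sqrt{|a_i|}\big\},
\]
and $\sum_{i\ge2}\sqrt{|a_i|}\ge\sqrt{a_*-a_1}$. This is enough, because
\[
\frac\Gamma h-(w\sqrt{a_1}-ha_1)=h(\sqrt{a_*}-\sqrt{a_1})^2\le\frac w2\big(1-8^{-1/2}\big)\sqrt{a_*-a_1}\le0.4\,w\sqrt{a_*-a_1}. \qedhere
\]
\end{proof}

\medskip\noindent\emph{The barrier can be crossed.}

\begin{lem}\label{l:flow}
Let $\ell=\lceil h^{-1/2}\rceil$, and let $\mathcal F$ be the set of configurations which are $\ell$-flat in $Q$. For every $\eps\in(0,1)$ and all small $h$,
\[
\sum_{\mathcal F}\mu f^2\le e^{(\Gamma+4\eps)/h}\,\cE_{Q^+}(f)+2e^{-1/h}\|f\|^2 .
\]
\end{lem}

\begin{proof}
We lead one long contour through a sequence of nearly Wulff-shaped polygons, changing a small part of it at a time and averaging over the short contours. Put $\delta=\eps/5\beta$, and take the centre of $Q$ as the origin.

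\smallskip\noindent\emph{Step 1: polygons.}
Choose a convex polygon $P$ of unit area, containing the origin in its interior, with $\mathcal W(P)^2/4\le\Gamma+\eps/2$. Its diameter is at most $3$. Add vertices along its sides until all sides of $(2w+1)P$ have $\ell^1$ length at most $\delta/100$.

Take a small $r_0>0$. Start with $r_0P$, and pass from $rP$ to $(r+r_0)P$ by moving the vertices outwards one after another. Stop at the first $rP$ with $r\ge2w$. This gives simple polygons $P_1,\dots,P_m$, which do not depend on $h$. Let $F_j=\mathcal W(P_j)-\operatorname{Area}(P_j)$. For a polygon between $rP$ and $(r+r_0)P$ we have $F_j\le r\mathcal W(P)-r^2+Cr_0$. So we can choose $r_0$ such that
\[
F_j\le\Gamma+\eps\ \text{ for all }j,\qquad F_m\le-2,
\]
and such that all sides of all $P_j$, as well as the perimeter of $P_1$, have $\ell^1$ length at most $\delta/50$.

\smallskip\noindent\emph{Step 2: random contours.}
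Let $\eta$ be small, depending on these polygons. For a vertex $x$ let $S_x$ be the square of radius $\eta/h$ around $x/h$. For a side $xy$, consider the paths from $x/h$ to $y/h$ within distance $\eta^2/h$ of the segment. By (W1) their total weight is at least
\begin{equation}\label{arcs}
\exp\{-(\tau(y-x)+o(1))/h\}.
\end{equation}
We modify this family three times, each time preserving \eqref{arcs}.
\begin{itemize}
\item Discard the paths longer than $2|y-x|_1/h$. Their total weight is negligible, since $q(\lambda)\le e^{-\beta|\lambda|}$.
\item Keep only the part of a path between its last visit to $S_x$ and its next visit to $S_y$. By \eqref{cluster}, removing end pieces of total length $n$ multiplies $q$ by at least $e^{(\beta-2)n-C}$. So the total weight drops by at most a constant factor.
\item Fix the two endpoints, at a polynomial cost.
\end{itemize}
Call the resulting paths the \emph{arcs} of the side $xy$.

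For each side of $P_j$ choose an arc, independently and with probability proportional to $q$. Join consecutive arcs by a fixed shortest path inside the square between them. For small $\eta$, different arcs are at distance at least a constant times $\eta/h$ from each other. So the result is a counterclockwise contour $\gamma$, of length of order $1/h$ and at distance at least $1/h$ from the boundary of $Q$. Let $\rho_j$ be its law.

With constants depending on the polygons only,
\[
a(\gamma)\ge\frac{\operatorname{Area}(P_j)-C\eta}{h^2},\qquad q(\gamma)\ge e^{-C\eta/h}\prod_{\text{arcs }\lambda}q(\lambda).
\]
The second inequality follows from \eqref{cluster}: the clusters meeting a junction contribute at most $C\eta/h$, and those meeting two arcs contribute $o(1)$. Hence, for $\eta$ and then $h$ small,
\begin{equation}\label{rho}
\rho_j(\gamma)\le q(\gamma)\,e^{ha(\gamma)}\,e^{(F_j+\eps/2)/h}.
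\end{equation}
Let $\rho_0$ be concentrated on the empty contour $\emptyset$. Couple $\gamma\sim\rho_j$ with $\gamma'\sim\rho_{j+1}$ by using the same arcs on the common sides. Then $\gamma'-\gamma$ is a closed walk of length at most $\delta/h$, so $\chi_{\gamma'}-\chi_\gamma$ is a $(\delta/h)$-move.

\smallskip\noindent\emph{Step 3: averaging over the short contours.}
Given $\phi\in\mathcal F$, remove all of its contours lying in $Q$, and call the result $b$. Let $\gamma$ be empty or one of the contours of Step 2. Let $\Omega(b,\gamma)$ consist of the configurations obtained from $b+\chi_\gamma$ by adding a compatible family of contours in $Q$ of length at most $\ell$. These sets are disjoint, the sets $\Omega(b,\emptyset)$ partition $\mathcal F$, and $\mu$ conditioned on $\Omega(b,\gamma)$ is a gas satisfying \eqref{small}. By \eqref{approx},
\[
\mu(\Omega(b,\gamma))=\mu(\Omega(b,\emptyset))\,q(\gamma)\,e^{ha(\gamma)+o(1/h)}
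\]
uniformly in $b$. With \eqref{rho} this gives
\begin{equation}\label{congestion}
\mu(\Omega(b,\emptyset))\,\rho_j(\gamma)\le\mu(\Omega(b,\gamma))\times
\begin{cases}e^{(\Gamma+2\eps)/h}&\text{for all }j,\\ e^{-1/h}&\text{for }j=m.\end{cases}
\end{equation}

Fix $b$. Let $g(\gamma)$ be the mean of $f$ on $\Omega(b,\gamma)$. Let $D(\gamma)$ be the mean on the same set of $\sum_u(f(\cdot+u)-f)^2$, the sum running over all $(\delta/h)$-moves. By Lemma \ref{l:poinc}, the variance of $f$ on $\Omega(b,\gamma)$ is at most $2D(\gamma)$.

Let $\gamma,\gamma'$ be a coupled pair. Condition the short contours to avoid the vertices of the closed walk $\gamma'-\gamma$. This turns the gases for $\gamma$ and for $\gamma'$ into the same law, whose density with respect to each of them is at most $e^{\delta/h}$. Under this law, compare $g(\gamma)$ with $f$, make the move $\chi_{\gamma'}-\chi_\gamma$, and compare $f$ with $g(\gamma')$. We obtain
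\[
(g(\gamma)-g(\gamma'))^2\le9e^{\delta/h}\big(D(\gamma)+D(\gamma')\big).
\]
Now average over the couplings and telescope from $j=0$ to $j=m$. The mean of $f^2$ on $\Omega(b,\emptyset)$ is at most $2D(\emptyset)+g(\emptyset)^2$, hence at most
\[
C(m)\,e^{\delta/h}\sum_{j=0}^m\sum_\gamma\rho_j(\gamma)D(\gamma)+2\sum_\gamma\rho_m(\gamma)g(\gamma)^2 .
\]
Multiply by $\mu(\Omega(b,\emptyset))$, use \eqref{congestion} and sum over $b$. Since the sets $\Omega(b,\gamma)$ are disjoint,
\[
\sum_{\mathcal F}\mu f^2\le C(m)\,e^{(\Gamma+2\eps+\delta)/h}\,\mathcal D_{\delta/h}(f)+2e^{-1/h}\|f\|^2 .
\]
The lemma follows from \eqref{Dn}.
\end{proof}

\section{Main result}\label{s:main}

Recall that $\Gamma=w^2/4$, where $w$ is the Wulff constant of the step tension \eqref{tau}.

\begin{thm}\label{t:main}
There is $\beta_0$ such that the following holds for every $\beta\ge\beta_0$ and $\eps>0$, for all sufficiently small $h>0$, and for all $L$ with $100\beta/h\le L\le\infty$.
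\begin{itemize}
\item[(a)] If $L$ is finite, the nucleation rate satisfies
\[
e^{-(\Gamma+\eps)/h}\le\lambda_L/L^2\le e^{-(\Gamma-\eps)/h}.
\]
\item[(b)] If $L\le e^{\beta^2/(200h)}$, then
\[
L^2e^{-(\Gamma+\eps)/h}\le\underline v_L\le\overline v_L\le L^2e^{-(\Gamma-\eps)/h}.
\]
\item[(c)] For every $L$, including $L=\infty$,
\[
e^{-(\Gamma+\eps)/h}\le\underline v_L\le\overline v_L\le e^{-(\Gamma/3-\eps)/h}.
\]
\end{itemize}
\end{thm}

\section{Proof of the main result}

We may take $\eps<1/10$. It suffices to prove the bounds with $\eps$ replaced by a fixed multiple of it. Put $K=\lceil h^{-2}\rceil$ and $M=2K+1$.

\medskip\noindent\emph{The nucleation rate.}
Add the inequalities of Lemmas \ref{l:rough} and \ref{l:flow}, with $\ell=\lceil h^{-1/2}\rceil$, and use \eqref{wbounds}. The terms with $\|f\|^2$ can be absorbed on the left, so
\[
\|f\|^2\le4e^{(\Gamma+4\eps)/h}\,\cE_{Q^+}(f).
\]
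The torus contains at least $L^2h^2/C$ disjoint translates of $Q^+$. Summing over them gives the lower bound in (a). For the upper bound take $f=\mathbf 1_{\mathcal R}$ and use Lemma \ref{l:exit}.

\medskip\noindent\emph{Upper bounds on the speed.}
Let $T\ge1$ and $L^2T\le e^{(\Gamma-\eps)/h}$. Start the process from $\nu^{\rm sub}$. Until it leaves $\mathcal R$ it agrees with the stationary process in which the exits are suppressed. By Lemma \ref{l:exit} and \eqref{tail}, with probability at least $1-e^{-\eps/2h}$ it stays in $\mathcal R$ and satisfies $\max|\phi|\le K$ throughout $[0,T]$. On this event its shifts by $\pm K$ enclose the process started from $0$, whose heights therefore do not reach $\pm M$.

Return to the process started from $0$, and let $\xi$ be its maximal height during $[0,T]$. When the maximum first reaches $jM$, we may restart from the constant configuration $jM$, by monotonicity. Hence $\mathbb P(\xi\ge jM)\le e^{-j\eps/2h}$, and
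\begin{equation}\label{xi}
\mathbb Ee^{\xi/M}\le3 .
\end{equation}
The same holds for the maximal depth. Restarting at the multiples of $T$, we see that each of $\max\phi_t$ and $-\min\phi_t$ is bounded by a sum of $\lceil t/T\rceil$ independent nonnegative variables satisfying \eqref{xi}. Taking $T=L^{-2}e^{(\Gamma-\eps)/h}$ gives
\begin{equation}\label{upper}
\overline v_L\le CM\,L^2e^{-(\Gamma-\eps)/h}
\end{equation}
whenever this $T$ is at least $1$. This is the upper bound in (b).

For (c) take $T=e^{(\Gamma/3-\eps)/h}$ and $R=\lceil C_1T\rceil$, with $C_1=C_1(\beta)$ large. If $L\le3R$, then \eqref{upper} is enough. Otherwise lift the process to $\mathbb Z^2$ and divide the plane into blocks of side $R$.

For a block $\Lambda$ and an integer $k$, run the dynamics during $[kT,(k+1)T]$ in the union of $\Lambda$ and its eight neighbours. Start it from $0$, and freeze the heights outside at $+\infty$. Let $\xi_{\Lambda,k}$ be the final maximum in $\Lambda$. In $\Lambda$ this process agrees with the one on the torus of side $3R$ driven by the same clocks, unless a chain of rings at neighbouring sites covers the distance $R$ in time $T$. For large $C_1$ such a chain has probability at most $e^{-T}$. In any case $\xi_{\Lambda,k}$ is at most the largest number of depositions at a site of $\Lambda$. By \eqref{xi} and the Cauchy--Schwarz inequality, $\mathbb Ee^{\xi_{\Lambda,k}/M}\le4$.

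By monotonicity, $\phi_{nT}(0)$ is at most the maximum of $\sum_{k<n}\xi_{\Lambda_k,k}$ over at most $9^n$ sequences of equal or neighbouring blocks. The terms of each sum are independent. Thus $\mathbb Ee^{\phi_{nT}(0)/M}\le36^n$, and $\overline v_L\le M\log36/T$. This is the upper bound in (c).

\medskip\noindent\emph{The lower bound for all sizes.}
Let $L$ be finite. Sum first over the vertical shifts of a configuration, and then over its gradients along a spanning tree. This gives $\mu(V\le a)\le e^{ha+L^2}$. Since $\mu(\phi_0)=1$,
\[
\mathbb P(V(\phi_t)\le a)\le e^{-\lambda_Lt}\,\mu(V\le a)^{1/2}\le e^{(ha+L^2)/2-\lambda_Lt}.
\]
Integrating in $a$ and using translation invariance, we get
\[
h\,\mathbb E\phi_t(0)\ge2t\lambda_L/L^2-2\ge2t\,e^{-(\Gamma+\eps)/h}-2 .
\]
The last expression does not depend on $L$, so the bound passes to $L=\infty$ at each fixed $t$. This completes the proof of (c).

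\medskip\noindent\emph{The lower bound in} (b).
It remains to gain the factor $L^2$, that is, to show that one nucleation yields a whole layer. Let $\Omega_k$ be the set of configurations equal to $k$ plus a compatible family of contours of length at most $n_0$. Let $\nu_k=\mu(\cdot\mid\Omega_k)$. These are shifts of one gas satisfying \eqref{small}, and
\[
Z_k:=\mu(\Omega_k)=e^{hL^2k}Z_0,\qquad Z_0\ge1 .
\]
Put $t_1=L^{-2}e^{(\Gamma+\eps)/h}$. We claim that for some $t_*\le t_1$ the process started from $\nu_0$ has, at time $t_*$, a law within $Ce^{-1/h}$ in total variation of a mixture of the $\nu_k$ with $k\ge1$.

Let $f_t$ be the density of this process with respect to $\mu$, and let $\mathcal H(t)=\sum\mu f_t\log f_t$. Then $\mathcal H(0)=-\log Z_0\le0$ and
\[
-\mathcal H'(t)=\cE(f_t,\log f_t)\ge4\cE(\sqrt{f_t}).
\]
The differentiation is legitimate because the rates are bounded and the heights have exponential tails. On the other hand, $\mathcal H(t)$ equals $\mathbb EH(\phi_t)$ minus the Shannon entropy of $\phi_t$. The latter is at most $L^2\log(C(1+t))$, since $\mathbb E|\phi_t(x)|\le C(1+t)$. By \eqref{tail} and \eqref{xi}, $\mathbb E\max\phi_{t_1}\le CMe^{2\eps/h}$. Hence
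\[
-\mathcal H(t_1)\le h\,\mathbb EV(\phi_{t_1})+L^2\log(C(1+t_1))\le L^2e^{3\eps/h}.
\]
So there is $t_*\in[t_1/2,t_1]$ such that $g=\sqrt{f_{t_*}}$ satisfies
\[
\|g\|=1,\qquad\cE(g)\le L^4e^{-(\Gamma-2\eps)/h}.
\]

Let $p$ be the law at time $t_*$. Cover the torus by at most $L^2$ squares $Q$, and recall that $L^6\le e^{0.03\beta^2/h}$. Lemma \ref{l:rough} with $\ell=n_0$, together with \eqref{wbounds}, gives
\[
p\Big(\phi\notin\bigcup_k\Omega_k\Big)\le L^2\big(e^{3.95\beta^2/h}\cE(g)+e^{-\beta n_0/3}\big)\le e^{-1/h}.
\]
Lemma \ref{l:poinc} and \eqref{Dn} give
\[
\sum_kZ_k\Var_{\nu_k}g\le2L^2|Q|\,e^{\beta^2/h}\,\cE(g)\le e^{-2/h}.
\]
Now $\nu_k|g^2-\nu_k(g^2)|\le2\big(\nu_k(g^2)\Var_{\nu_k}g\big)^{1/2}$. By the Cauchy--Schwarz inequality, $p$ is therefore within $3e^{-1/h}$ in $\ell^1$ of $\sum_kp(\Omega_k)\nu_k$. Finally, part (a) with $\eps/2$ gives $\lambda_Lt_1\ge e^{\eps/2h}$, so
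\[
\sum_{k\le0}p(\Omega_k)\le e^{-\lambda_Lt_*}\sum_{k\le0}(Z_k/Z_0)^{1/2}\le e^{-1/h}.
\]
The claim is proved.

Apply the claim $3K$ times, using invariance under vertical shifts. Starting from $\nu_{-K}$, the law at time $t_2=3Kt_*$ is within $CKe^{-1/h}$ of a mixture of the $\nu_k$ with $k\ge2K$. By \eqref{tail}, under $\nu_k$ all heights are within $K$ of $k$ except with probability $CL^2e^{-K}$. By monotonicity, the process started from $0$ thus satisfies
\[
\mathbb P(\min\phi_{t_2}\ge K)\ge1-CKe^{-1/h}.
\]
By \eqref{xi}, the negative part of $\min\phi_{t_2}$ has $L^2$ norm at most $CKMe^{2\eps/h}$. Its expectation therefore tends to zero, and $\mathbb E\min\phi_{t_2}\ge1$. The function $t\mapsto\mathbb E\min\phi_t$ is superadditive, again by monotonicity. We conclude that
\[
\underline v_L\ge\frac1{t_2}\ge\frac{L^2e^{-(\Gamma+\eps)/h}}{3K},
\]
which finishes the proof of Theorem \ref{t:main}. \qed

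\section{Conclusions}

We have shown that a perfect SOS face at low temperature grows at the speed predicted by nucleation theory, over an exponentially wide range of sizes. The constant is the barrier in the variational problem for a single monolayer.

The main remaining question is the constant for the infinite face, which we expect to be $\Gamma/3$, in agreement with the upper bound in Theorem \ref{t:main}(c). A proof would have to show that a supercritical monolayer spreads at speed $e^{-o(1/h)}$ over exponentially long distances, on a surface where other monolayers are spreading too. It would also be interesting to treat all temperatures below roughening, and the interface of the three-dimensional Ising model. In the latter case the moves of Lemma \ref{l:rough} would have to be replaced, since they rely on the subadditivity of the SOS energy.

\end{document}
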